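\documentclass[12pt]{article}
\usepackage{a4,parskip,amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{expl}[thm]{Example}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\cO{\mathcal O}
\def\E{\mathsf E}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\inte{\operatorname{int}}
\def\qed{$\Box$}

\begin{document}

\title{\bf On the obstacles to Hartogs extension and the inverse problem for envelopes of holomorphy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Hartogs extension for an unbounded domain in $\C^n$ is governed by the envelope of holomorphy of its exterior. We ask which envelopes exist. Our main result says that, for $n\ge3$, a connected open $2n$-manifold is diffeomorphic to the envelope of a domain in $\C^n$ if and only if it is parallelizable and has an exhausting Morse function with indices at most $n$. The domain can be taken diffeomorphic to a ball exactly when the manifold is also simply connected. For exteriors with smooth boundary and $n\ge2$ we find all envelopes that are determined at infinity. They include $X'\times\C$ for every Stein Riemann domain $X'$. Finally, for $n\ge3$, Hartogs extension can fail for a strictly pseudoconvex domain whose closure contains no pseudoconcave set.
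\end{abstract}

\section{Introduction}

Let $\Omega\subset\C^n$, $n\ge2$, be a domain with smooth connected boundary $M$, and put $\Omega^+=\C^n\setminus\overline\Omega$. One says that \emph{Hartogs extension} holds for $\Omega$ if each CR distribution on $M$ is the weak boundary value of a function holomorphic in $\Omega$. This is always so for bounded $\Omega$. Boggess, Dwilewicz and Porten \cite{BDP} proved that in general it is so exactly when the envelope of holomorphy $\E(\Omega^+)$ is $\C^n$. The obstacles to extension are therefore envelopes, and the question of their nature leads to an old inverse problem: \emph{which manifolds are envelopes of holomorphy of domains in $\C^n$?}

Three restrictions are classical. The envelope $\E(D)$ is spread over $\C^n$, so it is parallelizable. It is Stein, so it has an exhausting Morse function with indices at most $n$. By a theorem of Kerner \cite{K}, the map $\pi_1(D)\to\pi_1(\E(D))$ is onto.

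In the opposite direction, the closest earlier work is that of Forn\ae ss and Zame \cite{FZ}, who placed prescribed pieces of Riemann domains inside envelopes of domains in $\C^n$. Such a result does not determine the rest of the envelope. Stout \cite{St} found an envelope that is not diffeomorphic to a domain in $\C^n$, and further multi-sheeted examples are in \cite{J1,Ju,HP}. (We quote \cite{FZ,St,J1} from memory and use none of their results.) J\"oricke \cite{J2} singles out the problem of understanding invariants of $\E(D)$ through those of $D$. We show that the classical restrictions give the complete list of envelopes up to diffeomorphism.

\begin{thm}\label{main} {\bf (Main Theorem)}
Let $n\ge3$ and let $Z$ be a connected open smooth manifold of dimension $2n$. Then $Z$ is diffeomorphic to the envelope of holomorphy of a domain $D\subset\C^n$ if and only if $Z$ is parallelizable and has an exhausting Morse function without critical points of index greater than $n$. In that case $D$ can be chosen diffeomorphic to $\R^{2n}$ if and only if $Z$ is simply connected.
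\end{thm}

\begin{cor}\label{homotopy}
For $n\ge3$, the homotopy types of envelopes of domains in $\C^n$ are those of the connected countable CW complexes of dimension at most $n$. Every simply connected one occurs for a domain diffeomorphic to a ball.
\end{cor}

The theorem is modelled on Eliashberg's characterization of Stein manifolds \cite{E}, whose handle attachment we use. That such a $Z$ can be made a Stein Riemann domain is known \cite{FS}. This is not enough, since even very simple Stein Riemann domains are not envelopes of univalent domains (Example \ref{not}). The domain $D$ that we construct is not smoothly bounded, and we leave the classification for $n=2$ open.

For smooth boundaries, as in the Hartogs problem, we obtain an exact realization of Riemann domains. Let $B_R$ be the ball of radius $R$ about $0$. We call $\E(\Omega^+)$ \emph{determined at infinity} if, for every $R$, the set $\Omega^+\setminus\overline{B_R}$ contains a domain whose holomorphic functions all extend to $\E(\Omega^+)$.

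\begin{thm}\label{smooth}
For a Stein Riemann domain $\pi:X\to\C^n$, $n\ge2$, the following are equivalent:
\begin{itemize}
\item[\bf a)] For every $R$ the restriction $\cO(X)\to\cO(X\setminus\pi^{-1}(\overline{B_R}))$ is bijective.
\item[\bf b)] There is a domain $\Omega\subset\C^n$ with smooth connected boundary such that $\E(\Omega^+)$ is determined at infinity and equals $X$ as a Riemann domain.
\end{itemize}
\end{thm}

\begin{cor}\label{product}
For every Stein Riemann domain $X'$ over $\C^{n-1}$, $n\ge2$, the manifold $X'\times\C$ is biholomorphic to $\E(\Omega^+)$ for some $\Omega\subset\C^n$ with smooth connected boundary. There is also such an $\Omega$ for which $\E(\Omega^+)$ is biholomorphic to $\C^n$ and projects onto $\C^n$, although Hartogs extension fails.
\end{cor}

A closed set is \emph{pseudoconcave} if its complement is pseudoconvex. A nonempty pseudoconcave subset of $\overline\Omega$ prevents Hartogs extension \cite{BDP}. Complex hypersurfaces and the Wermer type sets of \cite{HST} are of this kind. In the last example of Corollary \ref{product} there is no such set.

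The authors of \cite{BDP} stress that the obstacles are not understood even for strictly pseudoconvex $\Omega$. In $\C^2$ the theory of removable boundary singularities (see \cite{CS}) shows that $\E(\Omega^+)$ is then univalent, so pseudoconcave sets are the only obstacles. This fails in all higher dimensions.

\begin{thm}\label{strict}
For every $n\ge3$ there is a strictly pseudoconvex domain $\Omega\subset\C^n$ with smooth connected boundary such that $\overline\Omega$ contains no nonempty pseudoconcave set and Hartogs extension fails. In particular $\E(\Omega^+)$ is multi-sheeted.
\end{thm}

Section 2 collects preliminaries. In Section 3 we construct thin univalent sets from which holomorphic functions extend to a given part of a Riemann domain. This yields Theorem \ref{smooth} in Section 4. The difficulty in the Main Theorem is that $D$ occupies an open set, over which no other sheet can be used later. Section 5 shapes the boundary so that these sheets become removable, and Section 6 completes the proof. Theorem \ref{strict} is proved in the final section, which is independent of Sections 3--6.

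\section{Preliminaries}

{\bf Riemann domains.}
Riemann domains $\pi:X\to\C^n$ are connected and unramified; see \cite{JP}. A subset of $X$ is \emph{univalent} if $\pi$ is injective on it. Balls $B(x,r)$, segments and polyhedra in $X$ are lifts of those in $\C^n$. By Oka's theorem, $X$ is Stein if and only if minus the logarithm of the boundary distance is plurisubharmonic. Hence increasing unions of Stein Riemann domains are Stein.

A domain $U\subset X$ is \emph{full} if every $f\in\cO(U)$ extends to $X$. A domain containing a full one is full. If $X$ is Stein and $U$ is full, then $X=\E(U)$, and no proper Stein open subset of $X$ contains $U$.

\medskip
{\bf Control.}
Let $\Sigma\subset X$ be connected, $V\subset X$ a domain and $x\in\Sigma\cap V$. We say that $\Sigma$ \emph{controls $V$ from $x$} if for every $f$ holomorphic near $\Sigma$ some $F\in\cO(V)$ has the same germ at $x$. Then $F$ and $f$ have the same germs along each path in $\Sigma\cap V$ that starts at $x$. Control from a fixed point is transitive.

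\begin{lem}\label{compact}
Let $X$ be Stein. Suppose that a domain $U$ controls $V_1$ from $x$, and let $V\Subset V_1$ be a domain containing $x$. Then some domain $U'\Subset U$ controls $V$ from $x$.
\end{lem}

{\bf Proof:}
Exhaust $U$ by domains $U_k\Subset U$ containing $x$. The direct limit of the $\E(U_k)$ is a Riemann domain whose boundary distance is the increasing limit of theirs. So it is Stein. It contains $U$ as a full domain and therefore equals $\E(U)$. By assumption $V_1$ lifts to $\E(U)$ through $x$. The compact set $\overline V$ then lifts to some $\E(U_k)$. \qed

\medskip
{\bf Removable sets.}
A closed proper subset $A$ of a connected Stein manifold $X$ is \emph{removable} if every function in $\cO(X\setminus A)$ extends to $X$. Then $X\setminus A$ is connected and full. As $H^1(X,\cO)=0$, removability means $H^1_A(X,\cO)=0$. Excision gives two rules.
\begin{itemize}
\item[(R1)] If two Stein manifolds contain $A$ as a closed proper subset and have a neighborhood of $A$ in common, then $A$ is removable in both or in neither.
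\item[(R2)] A finite disjoint union of removable sets is removable.
\end{itemize}

\medskip
{\bf Polyhedra and handles.}
A closed polyhedron of dimension at most $2n-2$ separates no domain. A generic polygonal arc has injective projection to $\C^n$, and this projection misses such a polyhedron except at prescribed endpoints. Regular neighborhoods are always taken smooth \cite{H}. The following is Eliashberg's handle attachment \cite{E}, \cite[Ch.~7 and 8]{CE}. It combines the $\mathcal C^0$-approximation of an attached disc by a totally real one with isotropic boundary and the surrounding of the latter.

\begin{thm}\label{eli}
Let $W$ be a compact smoothly bounded domain in a complex manifold of dimension $n\ge3$. Let $\Delta$ be an embedded disc of dimension $1\le k\le n$, attached transversally to $W$ from outside, and let $\partial W$ be strictly pseudoconvex near $\partial\Delta$. For every small neighborhood $\mathcal N$ of $\Delta$ there is a compact smoothly bounded domain $W^+\supset W$ which equals $W$ outside $\mathcal N$, has strictly pseudoconvex boundary in $\mathcal N$, and is isotopic to the union of $W$ and a handle with core $\Delta$.
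\end{thm}

\section{Univalent frames}

We begin with a form of the local Bochner tube theorem, see \cite{Ko}. Let $\Gamma\subset\R^n$ be the union of the segments $[-e_j,e_j]$, where $e_1,\dots,e_n$ is the standard basis.

\begin{lem}\label{cell}
There are $c,R>0$ such that $\Sigma_0=\Gamma+i[-R,R]^n$ controls $B(0,c)$ from $0$.
\end{lem}

{\bf Proof:}
Choose $h_1,\dots,h_n$ holomorphic in the unit disc and smooth up to the circle, with $h_j(0)=c>0$. We require that on the circle the functions $\Re h_j$ take values in $[0,1]$ and have disjoint supports. Put $R=c+\max_j\sup|\Im h_j|$. For $t\in[-1,1]^n$ and $y\in[-c,c]^n$ the disc
\[
\zeta\mapsto\bigl(t_1h_1(\zeta)+iy_1,\dots,t_nh_n(\zeta)+iy_n\bigr)
\]
has its boundary in $\Sigma_0$, and it is constant for $t=0$. If $G$ is a connected neighborhood of $\Sigma_0$, the continuity principle lifts the whole family to $\E(G)$. The centers $ct+iy$ give a section of $\E(G)$ over the cube $[-c,c]^{2n}$ through the point $0\in G$. \qed

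Let $n\ge3$. A \emph{cell} is a set $a+\lambda\Sigma_0$, $\lambda>0$, or a lift of it. It has dimension $n+1\le2n-2$ and collapses to its center $a$. A finite union $T\subset\C^n$ of cells and segments is called \emph{thin}. The real part of a thin set is a graph in $\R^n$, and a generic translate of one graph misses another. Hence
\begin{equation}\label{generic}
(a+\lambda\Sigma_0)\cap T=\emptyset\quad\text{for a dense set of }a\in\C^n .
\end{equation}

A \emph{frame} is a compact connected univalent set consisting of finitely many disjoint cells and a finite polygonal graph that meets each cell exactly in its center. It collapses to this graph. If the graph is a tree, we speak of a \emph{tree frame}. A \emph{wall} is a closed set that lies locally in a finite union of closed smooth real hypersurfaces whose Levi forms vanish nowhere.

\begin{prop}\label{frame}
Let $U$ be a Riemann domain over $\C^n$, $n\ge3$, let $N\subset U$ be a wall, $V\Subset U$ a domain and $x\in V$. Then $V$ is controlled from $x$ by a frame in $U$ whose cells miss $N$. If all loops in a neighborhood of $\overline V$ are contractible in $U$, it can be chosen a tree frame.
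\end{prop}

In the proof, each arc only has to join two points within an open set. So the graph can be put in general position with respect to any given hypersurface that misses $x$.

{\bf Proof:}
All frames below lie in $U$ and have their cells off $N$. Call a ball $B\subset U$ \emph{good} if, for every thin $T$, some tree frame with projection disjoint from $T$ controls $B$ from a point of its graph. Balls inside a good ball $B$ are good, since we may prolong the graph by a generic arc in $B$.

{\bf Claim.} \emph{Let $G\subset U$ be a domain covered by good balls, $V\Subset G$ a domain, $x\in V$, and $T$ a thin set with $\pi(x)\notin T$. Then a frame with projection disjoint from $T$ controls $V$ from $x$. If loops near $\overline V$ are contractible in $G$, a tree frame does so.}

Choose a smoothly bounded domain $V'$ with $V\Subset V'\Subset G$ and a compact set $K$ with $\overline{V'}\subset K\subset G$. In the second case we arrange that all loops in $V'$ are contractible in $K$. Take $r>0$ such that $B(y,4r)$ is good for $y\in K$ and lies in $V'$ for $y\in\overline V$.

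Let $\gamma$ be a path in $K$ starting at $x$. Divide it by points $y_0=x,y_1,\dots,y_k$ so that the piece from $y_i$ to $y_{i+1}$ lies in $B(y_i,r)$. Run a generic polygonal arc from $x$ through points $y_i'\in B(y_i,r)$, passing from $y'_i$ to $y'_{i+1}$ within $B(y_i,4r)$. At each $y_i'$ attach, by an arc in $B(y_i,4r)$, a tree frame that controls this ball. We make these choices one after another, each avoiding $T$ and the projections of the earlier pieces. The result is a tree frame.

A function $f$ holomorphic near it yields functions on the balls $B(y_i,4r)$ which agree with $f$ at $y_i'$ and $y'_{i+1}$. So $f$ continues analytically along $\gamma$, with radius of convergence at least $3r$ throughout. We say that the frame \emph{carries} $\gamma$. In the same way one tree frame can carry any finite family of paths from $x$.

Cover $\overline V$ by balls $B_i=B(p_i,r)$ with $p_i\in V$ and $p_1=x$. Carry paths $\gamma_i$ from $x$ to $p_i$ in $V$, with $\gamma_1$ constant. Each $f$ then gives functions $F_i\in\cO(B(p_i,4r))$, and we need $F_i=F_j$ on $B_i\cap B_j$ whenever these balls meet.

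In general we force this by joining the ends of the two arcs by an arc in $B_i\cup B_j$. In the second case we proceed differently. The path $\gamma_i$, followed by the segment $[p_i,p_j]$, is homotopic to $\gamma_j$ in $K$. Pick finitely many paths of the homotopy, including the first and the last, so that consecutive ones are uniformly $r$-close, and carry them too. As in the monodromy theorem, continuation along all of them gives the same germ at $p_j$. In both cases the $F_i$ glue over $V$, and the claim follows.

It remains to show that the closed set $A$ of points lying in no good ball is empty. By Lemma \ref{cell} and (\ref{generic}) we have $A\subset N$. Suppose $A\ne\emptyset$. Discarding the hypersurfaces in the definition of a wall one at a time, we find $p\in A$ near which $A$ lies in a single hypersurface $H$ with nonzero Levi form.

Levi's construction gives, in suitable coordinates near $p$, a small polydisc $P\ni p$ and a Hartogs figure $V$ with hull $P$ whose closure misses $H$. A slightly larger Hartogs figure $G$ still misses $H$. It is simply connected and covered by good balls. By the claim, for every thin $T$ a tree frame avoiding $T$ controls $V$, and hence $P$. Thus small balls about $p$ are good, a contradiction. \qed

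In dimension two, (\ref{generic}) fails, and we use a substitute. Statements of this type, without the wall, go back to \cite{FZ}.

\begin{prop}\label{two}
Let $U$ be a Riemann domain over $\C^2$, $V\Subset U$ a domain and $x\in V$. Then $V$ is controlled from $x$ by a compact connected univalent polyhedron in $U$ of dimension at most $2$.
\end{prop}

{\bf Proof:}
Let $Q_1,Q_2\subset\C$ be closed squares with vertices $a_1,a_2$. A \emph{figure} is the union of
\[
\partial Q_1\times\partial Q_2,\qquad Q_1\times\{a_2\},\qquad\{a_1\}\times Q_2
\]
and the segment from $(a_1,a_2)$ to the center of $Q_1\times Q_2$. Applying Hartogs' lemma first to the discs $Q_1\times\{w\}$, $w\in\partial Q_2$, and then to the discs $\{z\}\times Q_2$, we see that it controls the open product from its center.

Suppose that finitely many convex open sets $P_i$ with connected union are controlled from points $q_i$. Whenever $P_i$ meets $P_j$, add an arc that runs from $q_i$ within $P_i$ to $P_i\cap P_j$ and then within $P_j$ to $q_j$. The resulting set controls $\bigcup P_i$. In particular, if $G'\Subset G\subset\C^2$ are domains, then $G'$ is controlled from any of its points by a finite union of segments and arbitrarily small figures in $G$.

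Cover $\overline V$ by balls $B(p_i,r)$ meeting $V$, with $B(p_i,3r)\subset U$. We construct successively sets $\Sigma_i\subset B(p_i,3r)$ that control $B(p_i,r)$ and whose projections are disjoint and miss $\pi(x)$. They will be unions of segments and figures of diameter less than $r$, with all complex squares projecting to different complex lines. Identify $B=B(p_i,3r)$ with its projection, and let $T$ consist of $\pi(x)$ and the projections of the earlier sets.

We show that every $f\in\cO(B\setminus T)$ extends to $B(p_i,2r)$. As $T$ does not separate locally, the points of $T\cap B$ to which $f$ does not extend form a well defined closed set $A$. Off the complex squares, $T$ lies in finitely many totally real planes. These are removable, so $A$ lies in the squares.

Let $L$ be the line through one of the squares, and suppose that it meets $B(p_i,2r)$. Delete from $L\cap B$ its finitely many points on the other lines. The remaining set is connected and is not contained in the square. By Hartogs' lemma $A$ meets it in an open and closed subset, which must be empty. So $A\cap B(p_i,2r)$ is finite, hence empty.

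By Lemma \ref{compact}, some $G'\Subset B\setminus T$ controls $B(p_i,r)$. The second paragraph provides $\Sigma_i\subset B\setminus T$ controlling $G'$. Finally we join the $\Sigma_i$ and $x$ by generic arcs, as described there. \qed

\section{Outer domains with smooth boundary}

{\bf Proof of Theorem \ref{smooth}:}
Assume {\bf (b)}. Then some component $U$ of $X\setminus\pi^{-1}(\overline{B_R})$ is full. If $U_1$ were another component, $X\setminus\overline{U_1}$ would be a proper pseudoconvex open set containing $U$. This is impossible, and {\bf (a)} follows.

Assume {\bf (a)}. We choose radii $R_j\to\infty$, points $x_j$ in the full domains $U_j=X\setminus\pi^{-1}(\overline{B_{R_j}})$, and increasing domains $V_j\Subset X$ that contain $x_j$ and exhaust $X$. Suppose that the $j$-th choices are made. Lemma \ref{compact} and Proposition \ref{frame} or \ref{two} give a compact connected univalent polyhedron $\Sigma_j\subset U_j$, of dimension at most $2n-2$, that controls $V_j$ from $x_j$. Take $R_{j+1}$ so large that $\pi(\Sigma_j)\subset B_{R_{j+1}}$. Then take $x_{j+1}\in U_{j+1}$, a path $\gamma_j$ in $U_j$ from $x_j$ to $x_{j+1}$, and $V_{j+1}\supset V_j\cup\gamma_j$.

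When all $\Sigma_j$ are chosen, replace each $\gamma_j$ by a generic polygonal arc in $U_j\cap V_{j+1}$. Then $\pi$ maps $\Sigma=\bigcup_j(\Sigma_j\cup\gamma_j)$ properly and injectively onto a closed connected polyhedron of codimension at least two. The inverse map extends to a section of $X$ over a neighborhood. Let $\overline{\Omega^+}$ be a regular neighborhood of $\pi(\Sigma)$ within it. Its boundary and its complement $\Omega$ are connected, because $\pi(\Sigma)$ separates no domain.

Let $f$ be holomorphic on a connected neighborhood of a tail $\bigcup_{j\ge k}(\Sigma_j\cup\gamma_j)$. For $j\ge k$ its germ at $x_j$ extends to $F_j\in\cO(V_j)$. Since $\gamma_j\subset V_{j+1}$, the function $F_{j+1}$ agrees with $f$ at $x_j$, and so with $F_j$. Thus $f$ extends to $X$. Hence $\E(\Omega^+)=X$. As the tail lies in $U_k$, the envelope is determined at infinity. \qed

{\bf Proof of Corollary \ref{product}:}
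We may assume that the projection $\pi'$ of $X'$ is unbounded. Otherwise let $b$ be a point of largest norm in the closure of $\pi'(X')$. The complex hyperplane tangent to the sphere at $b$ misses $\pi'(X')$, and we send it to infinity by a projective transformation.

Let $\pi(x,w)=(\pi'(x),w)$ on $X=X'\times\C$. The complement of $\pi^{-1}(\overline{B_R})$ is connected. It contains $X'\times\{|w|>R\}$ and the nonempty set $\{|\pi'|>R\}\times\C$. Laurent expansion in $w$ now proves {\bf (a)}.

For the last assertion let $X'=\C^{n-1}$, and let $\pi'$ replace $z_1$ by $\psi(z_1)=\int_0^{z_1}e^{t^2}dt$. The function $\psi$ is locally injective but not injective. It is odd and vanishes at $0$, so it is onto by Picard's theorem. The envelope is thus multi-sheeted, and Hartogs extension fails by \cite{BDP}. \qed

If the complement of a closed set is pseudoconvex and contains $\Omega^+$, it contains the projection of $\E(\Omega^+)$. So in the last example $\overline\Omega$ contains no nonempty pseudoconcave set.

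\section{Removability near the boundary}

The boundary of a Riemann domain is a real obstruction, as shown by

\begin{expl}\label{not}\rm
Let $W$ be a compact strictly pseudoconvex domain in a Riemann domain. Suppose that over some point there are exactly two boundary points $p,q$, and that the two branches of $\pi(\partial W)$ cross transversally. Two overlapping balls on different sheets, joined by a thin handle, are an example. Then $\inte W$ contains no full univalent domain $D$.

Indeed, a full domain accumulates at every point of $\partial W$, since otherwise we could cut off a cap and get a smaller Stein domain containing it. If $D$ is also univalent, the open set $\pi(D)$ must then miss $\pi(\partial W)$. So the number of sheets of $\inte W$ is constant over $\pi(D)$. But $D$ has points near $p$ over both sides of the branch through $q$, where these numbers differ by one. \qed
\end{expl}

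We get around this by letting $\pi(D)$ cross $\pi(\partial W)$ only in thin tubes, at places where the boundary contains analytic discs. From now on $n\ge3$. A point of $\partial W$ is \emph{flat} if near it
\[
W=\{\Re\zeta_1+|\zeta_3|^2\le\mathrm{const}\}
\]
in suitable holomorphic coordinates $\zeta$. There the Levi form is nonzero, and the boundary is foliated by $\zeta_2$-discs.

\begin{defi}
A \emph{block} is a compact connected smoothly bounded pseudoconvex domain $W$ in a Riemann domain such that the Levi form of $\partial W$ vanishes nowhere, and the strictly pseudoconvex points together with the flat points are dense in $\partial W$. A domain $D\Subset\inte W$, with $C=\pi(\overline D)$, is \emph{adapted} to $W$ if
\begin{itemize}
\item[(i)] $\overline D$ is univalent and is a regular neighborhood of a finite graph;
\item[(ii)] $W\cap\pi^{-1}(C)$ is a regular neighborhood of a properly embedded graph in $W$, and it meets $\partial W$ transversally;
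\item[(iii)] $\partial W\cap\pi^{-1}(C)$ and the points where $\partial W$ is not strictly pseudoconvex lie in the interior of a finite union of disjoint closed discs in $\partial W$;
\item[(iv)] $A=\inte W\cap\pi^{-1}(C)$ is removable in $\inte W$.
\end{itemize}
\end{defi}

First we enlarge the block and keep $D$.

\begin{lem}\label{handle}
Let $D$ be adapted to $W$. Let $Z'$ be a smooth manifold obtained from $W$ by attaching a handle of index $1\le k\le n$, with a trivialization of $TZ'$ whose restriction to $W$ is homotopic to $d\pi$. Then there is a block $W^+\supset W$, obtained by attaching the same handle, such that $d\pi$ is homotopic to the trivialization on $W^+$, the set $A$ is unchanged, and $D$ is adapted to $W^+$.
\end{lem}

{\bf Proof:}
After an isotopy, the boundary of the core $\Delta$ misses the discs in (iii). Since $k<2n$, the Smale--Hirsch theorem \cite{EM} extends $\pi$ to a smooth immersion $g$ of a neighborhood of $W\cup\Delta$ into $\C^n$, with $dg$ homotopic to the trivialization.

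Choose a slightly larger regular neighborhood $C'$ of $C$ that misses $g(\partial\Delta)$. The set $C$ is a regular neighborhood of a graph, which we may assume disjoint from $g(\Delta)$, as $k+1<2n$. So an isotopy of $\C^n$ supported in $C'$ moves $g(\Delta)$ off $C$. We apply it to $g$ near $\Delta$ only. This is a regular homotopy near $W\cup\Delta$, stationary near $W$.

Pull back the complex structure by the new immersion. Apply Theorem \ref{eli} with a neighborhood $\mathcal N$ that misses the discs in (iii) and projects outside $C$. Properties (i)--(iii) persist, and (iv) follows from (R1). \qed

Next we enlarge $D$ and change the block slightly. Note that
\[
U=\inte W\setminus A\quad\text{contains the wall}\quad N=U\cap\pi^{-1}(\pi(\partial W)).
\]

\begin{lem}\label{window}
Let $D$ be adapted to $W$, and let $\Sigma\subset U$ be a frame whose cells miss $N$. Let $\Sigma'$ be the union of $\Sigma$ and an arc that runs in $U$ from its graph to an endpoint on $\partial D$. Suppose that the graph and the arc are in general position. For every compact set $K\subset\inte W$ containing $\overline D\cup\Sigma'$ there are a block $W'\subset W$, obtained from $W$ by a small isotopy supported off $K$, and a domain $D'\supset D\cup\Sigma'$ adapted to $W'$. If $\overline D$ is a smooth ball and $\Sigma$ is a tree frame, then $\overline{D'}$ is a smooth ball.
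\end{lem}

{\bf Proof:}
By general position only finitely many points $p\in\partial W$ lie over $\pi(\Sigma')$. At each of them a segment crosses $\partial W$ transversally. Moreover $p$ is flat or strictly pseudoconvex, and it is not on the rim of a disc in (iii).

\emph{Step 1: making the crossings flat.}
Let $p$ be strictly pseudoconvex. Choose coordinates centered at $p$ and a strictly plurisubharmonic defining function
\[
\rho=\Re\zeta_1+g(\zeta),\qquad g=O(|\zeta|^2),\qquad g-|\zeta_3|^2\ge c|\zeta|^2,\quad c>0 .
\]
For small $\epsilon>0$ put $\tau=\Re\zeta_1+|\zeta_3|^2+\epsilon$. Let $\rho'$ be a regularized maximum of $\rho$ and $\tau$ which equals their maximum where $|\rho-\tau|\ge\epsilon/4$ and has positive derivatives in both arguments elsewhere. Then $\rho'=\rho$ for $|\zeta|^2\ge2\epsilon/c$. Where they differ, $d\rho'$ is close to $d\Re\zeta_1$. So replacing $\rho$ by $\rho'$ changes $W$ by a small isotopy near $p$.

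The function $\rho'$ is strictly plurisubharmonic except on the closed set $\{\tau\ge\rho+\epsilon/4\}$, where it equals $\tau$. Hence the new domain is a block. The segment crosses the new boundary once near $p$, transversally, at a point with $|\zeta|=O(\epsilon)$. There $g=O(\epsilon^2)$, so the point is flat.

Doing this at every such $p$ gives $W'$. The changes avoid $K$, the closure of $A$ and the preimages of the cells. Put $X=\inte W'$. By (R1), $A$ is removable in $X$.

\emph{Step 2: thickening.}
Let $\overline{D^\delta}$ be $\overline D$ with a thin regular neighborhood of $\Sigma'$ attached, so that these sets decrease to $\overline D\cup\Sigma'$ as $\delta\downarrow0$. For small $\delta$, properties (i)--(iii) hold, because only segments cross the boundary. The last assertion of the lemma holds too, because a tree frame is collapsible. It remains to prove that $A^\delta=X\cap\pi^{-1}(\pi(\overline{D^\delta}))$ is removable for small $\delta$.

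Let $S=X\cap\pi^{-1}(\pi(\Sigma'))$. By Lemma \ref{cell} and (\ref{generic}), each point of $S\setminus A$ lies in a ball controlled by a cell that misses $A\cup S$. Since $S$ does not separate this ball, functions holomorphic off $A\cup S$ extend across $S\setminus A$. So $X\setminus(A\cup S)$ is full.

At each new crossing point $q$ use flat coordinates. The intersection of $X$ with a polydisc about $q$ is the product of a convex domain and a $\zeta_2$-disc. Let $O_q$ be the intersection of $X$ with a much smaller closed polydisc. By Hartogs' lemma it is removable in that product, and by (R1) in $X$. We take the $O_q$ disjoint from each other and from $A$. By (R2) the set $O=A\cup\bigcup O_q$ is removable.

For all small $\delta$ the sets $A^\delta\setminus O$ lie in a fixed compact subset of $X$. Let $L\Subset X$ be a domain containing this compact set, with boundary parallel and close to $\partial W'$. By (ii), both $X\setminus A^\delta$ and $L\setminus A^\delta$ are connected for small $\delta$. By Lemma \ref{compact}, a relatively compact subdomain of $X\setminus(A\cup S)$ controls $L$. It misses $A^\delta$ if $\delta$ is small.

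Now let $f\in\cO(X\setminus A^\delta)$. We obtain $F\in\cO(L)$ that agrees with $f$ near one point, hence on $L\setminus A^\delta$. Together they define a function on $L\cup(X\setminus A^\delta)\supset X\setminus O$. Its restriction to $X\setminus O$ extends to $X$, and the extension equals $f$ on the connected set $X\setminus A^\delta$. We put $D'=D^\delta$. \qed

\section{Construction of the envelope}

{\bf Proof of Theorem \ref{main}:}
Necessity was explained in the introduction. For sufficiency fix a trivialization of $TZ$. After cancelling superfluous $0$-handles, $Z$ is exhausted by compact connected manifolds $Z_0\subset Z_1\subset\dots$, where $Z_0$ is a ball and $Z_{k+1}$ arises from $Z_k$ by adding a collar and at most one handle, of index between $1$ and $n$.

We construct blocks $W_j$ diffeomorphic to $Z_{k_j}$, $k_j\to\infty$, with $d\pi$ homotopic to the trivialization, and domains $D_j$ adapted to $W_j$. Start with a closed ball $W_0\subset\C^n$ and a smaller concentric ball $D_0$. Given $W_j$ and $D_j$, write $A_j$ and $U_j$ for the corresponding sets $A$ and $U$, and proceed as follows.

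{\bf 1.} Let $V_j$ be the set of points of $W_j$ whose boundary distance exceeds a small constant. It is Stein, and $\overline{V_j}$ is $W_j$ minus a collar. We arrange that $V_j$ contains $\overline{D_j}$ and, for $j>0$, also $\overline{V_{j-1}}$. Fix $x\in U_j\cap V_j$ close to $\partial D_j$. By (iv) and Lemma \ref{compact}, a domain $U'\Subset U_j$ controls $V_j$ from $x$.

{\bf 2.} By repeated use of Lemma \ref{handle}, enlarge $W_j$ to a block $W^+\cong Z_{k_{j+1}}$ with $k_{j+1}>k_j$. Put $U^+=\inte W^+\setminus A_j$. If $Z$ is simply connected, take $k_{j+1}$ so large that the finitely generated group $\pi_1(W_j)$ maps trivially to $\pi_1(W^+)$. By (ii), $\pi_1(U^+)\cong\pi_1(W^+)$. So all loops in $U_j$ are then contractible in $U^+$.

{\bf 3.} Move $x$ slightly, off the wall of $W^+$. Proposition \ref{frame} gives a frame $\Sigma\subset U^+$ in general position, with cells off this wall, which controls $U'$ and hence $V_j$ from $x$. If $Z$ is simply connected, we take a tree frame. Join $x$ to $\partial D_j$ by a short generic arc in $V_j$ to obtain $\Sigma'$.

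{\bf 4.} Lemma \ref{window}, applied to $W^+$ with $K=\overline{V_j}\cup\Sigma'$, gives $W_{j+1}$ and $D_{j+1}\supset D_j\cup\Sigma'$.

Put $X=\bigcup V_j$ and $D=\bigcup D_j$. As an increasing union of Stein Riemann domains, $X$ is a Stein Riemann domain. By construction $\overline{V_{j+1}}$ arises from $\overline{V_j}$ by adding a collar and the handles of $Z_{k_{j+1}}\setminus Z_{k_j}$. So diffeomorphisms $\overline{V_j}\to Z_{k_j}$ can be extended step by step, and $X$ is diffeomorphic to $Z$.

The domain $D\subset X$ is univalent. Let $f\in\cO(D)$. By Step 3 there is $F_j\in\cO(V_j)$ that agrees with $f$ at $x$, hence along the short arc and on $D_j$. The $F_j$ all agree on $D_0$, so they glue to an extension of $f$ to $X$. Therefore $X$ is the envelope of holomorphy of $\pi(D)$.

If $Z$ is simply connected, every $\overline{D_j}$ is a smooth ball. An increasing union of open sets diffeomorphic to $\R^{2n}$ is diffeomorphic to $\R^{2n}$, by the disc theorem. This completes the proof. \qed

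{\bf Proof of Corollary \ref{homotopy}:}
Take a connected countable complex of dimension at most $n$ with one $0$-cell. Order its cells so that each is attached to earlier ones. We thicken it to a parallelizable $2n$-dimensional handlebody, one cell at a time.

By general position the attaching map of a $k$-cell is homotopic to an embedding of $S^{k-1}$ in the boundary. Its normal bundle is stably trivial of rank $2n-k\ge k$, hence trivial. Since $\pi_{k-1}(O(2n-k))\to\pi_{k-1}(O(2n))$ is onto, some framing lets the parallelization extend over the handle. Now apply Theorem \ref{main}. The converse is Morse theory. \qed

\section{Strictly pseudoconvex domains}

We prove Theorem \ref{strict}. The example is built over a polydisc and transplanted to $\C^n$ by a Fatou--Bieberbach domain whose slices are almost polydiscs. Domains with such slices are known from \cite{G}. We need an additional property, so we use an explicit one.

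\paragraph{A basin of attraction.}
Write points as $(z,w)\in\C^m\times\C$, $m=n-1\ge2$, and let $\|z\|=\max|z_j|$. Put $r=0.99$, $s=1.01$, $R=e^6$ and $a=10^{-3}/R$. The map
\[
\Phi(z,w)=(z',w')=(z_1^2+aw,\ z_2^2+az_1,\ \dots,\ z_m^2+az_{m-1},\ az_m)
\]
is an automorphism of $\C^n$ with attracting fixed point $0$. Its basin $G$ is biholomorphic to $\C^n$ \cite{RR}. We have
\begin{equation}\label{est}
\bigl|\,\|z'\|-\|z\|^2\bigr|\le a\max(\|z\|,|w|),\qquad |w'|\le a\|z\| .
\end{equation}
So $\Phi$ maps $P=\{\|z\|<r,\ |w|<R\}$ into the polydisc of radius $r$, on which it shrinks the maximum norm by the factor $r+a<1$. The set $\{\|z\|\ge s,\ |w|\le R\|z\|\}$ is invariant, and its orbits tend to infinity. Hence
\[
P\subset G,\qquad G\cap\{|w|\le R\}\subset\{\|z\|<s\}.
\]

\begin{lem}\label{over}
A nonempty pseudoconcave subset $A$ of $G$ on which $|w|\le e^5$ has a point over every $z$ with $\|z\|<r$.
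\end{lem}

{\bf Proof:}
Suppose first that $A$ meets $P$. The set of $z$ with $\|z\|<r$ over which $A$ has no point is open. It is relatively closed by the continuity principle for vertical discs in $P\setminus A$. So it is empty.

In general, all sets $\Phi^k(A)$ satisfy the hypothesis, and they meet $P$ for large $k$. If $\Phi^{k+1}(A)$ meets $P$, it contains a point with $z'=0$. By (\ref{est}) the preimage of this point has $\|z\|^2\le aR$, so $\Phi^k(A)$ meets $P$. By descending induction $A$ meets $P$. \qed

\paragraph{A shell without pseudoconcave sets.}
Let $t=\log|w|$, $x=\Re z_1$, $\epsilon=1/(10m)$, and
\[
u_1=|z_1+z_2|^2+\epsilon|z|^2-3x-\tfrac{13}4,\qquad
u_2=\tfrac{17}4-|z_1-z_2|^2-\epsilon|z|^2 .
\]
Both $u_1$ and $-u_2$ are strictly plurisubharmonic. On $Q=\{\|z\|\le s\}$ we have $|z_1\pm z_2|^2\le4.09$, $2|z_1|^2+2|z_2|^2\le4.09$ and $\epsilon|z|^2\le0.11$. Therefore
\begin{equation}\label{ineq}
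u_1<1-3x,\qquad 0<u_2<5,\qquad u_1<u_2\qquad\text{on }Q .
\end{equation}

\begin{lem}\label{none}
There is no nonempty pseudoconcave set $A\subset G\cap\{|w|\le e^5\}$ with $u_1\le t\le u_2$ on $A\cap P$.
\end{lem}

{\bf Proof:}
By Lemma \ref{over} the fibers of $A$ over $\|z\|<r$ are nonempty. Let $\nu(z)\le\mu(z)$ be the minimum and maximum of $t$ on them. Hartogs' theorem on the radius of a pseudoconvex domain, applied at $w=0$ and at $w=\infty$, shows that $-\nu$ and $\mu$ are plurisubharmonic. Average over the circles $(\zeta,\zeta,0,\dots,0)$ and $(\zeta,-\zeta,0,\dots,0)$, $|\zeta|=0.98$. This gives
\[
\nu(0)\ge4(0.98)^2-\tfrac{13}4>\tfrac12,\qquad
\mu(0)\le\tfrac{17}4-4(0.98)^2<\tfrac12,
\]
a contradiction. \qed

\paragraph{A function with two branches.}
We connect the two sides of the shell by the hypersurface $S=\{w=e^{10z_1-5}\}$. Over $Q$ consider
\[
K_1=\{t\le1-3x\}\quad(\text{including }w=0),\qquad K_2=\{0\le t\le6\}.
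\]
Both contain $(0,2)$ as an interior point. Identifying $S$ with the $z$-space, we have
\[
S\cap K_1=Q\cap\{x\le6/13\},\qquad S\cap K_2=Q\cap\{x\ge1/2\}.
\]
These are disjoint convex compact sets, so their union is polynomially convex.

Work over an open polydisc slightly larger than $Q$. Enlarging the defining inequalities slightly, we get Stein neighborhoods $Y_i$ in which the $K_i$ are holomorphically convex, $i=1,2$. Let $Y_3$ be a tube around $S$ so thin that $Y_1\cap Y_2\cap Y_3=\emptyset$. Glue $Y_3$ to $Y_1$ and to $Y_2$ along the intersections, but keep $Y_1$ and $Y_2$ apart. The result is a Riemann domain $Y$, in which $S$ is a closed Stein submanifold and $K_1,K_2$ are disjoint.

We use the following theorem \cite{Co}, \cite[Theorem 3.2.1]{F}. If $S$ is a closed Stein subvariety, $K$ is compact and holomorphically convex in a Stein neighborhood, and $K\cap S$ is $\cO(S)$-convex, then $K\cup S$ has a Stein neighborhood. Hence there is a function $f$, holomorphic near $K_1\cup K_2\cup S$ in $Y$, with different values at the two points over $(0,2)$.

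\paragraph{The domain.}
Over $Q$ put
\[
\varphi_1=u_1-t,\qquad\varphi_2=t-u_2,\qquad
\varphi_3=|z|^2+\log\delta-\log|w-e^{10z_1-5}|,
\]
and $\varphi=\sum_ie^{k\varphi_i}$. Where $\varphi$ is finite, it is smooth and strictly plurisubharmonic. Choose $\delta$ small, then $k$ large, and then a regular value $c\in(\frac12,1)$ of $\varphi$.

The set $\{\varphi\ge c\}$ is covered by the sets $E_i=\{\varphi_i>-2/k\}$. By (\ref{ineq}), $E_1$ and $E_2$ are disjoint, $E_1\subset K_1$, and $E_2\cap\{t\le6\}\subset K_2$. The set $E_3$ is a thin tube around $S$ on which $f$ is defined. So $f$ induces a single-valued holomorphic function, again denoted by $f$, near $\{\varphi\ge c\}$ in $G\cap\{|w|<R\}$. Put
\[
D^*=\bigl(G\cap\{|w|>e^5\}\bigr)\cup\bigl(G\cap\{|w|<R,\ \varphi>c\}\bigr).
\]
Since $\varphi>1$ for $t\ge5$, the boundary of $D^*$ in $G$ is a smooth strictly pseudoconvex hypersurface in $\{|w|<e^5\}$, and $D^*$ is on its concave side.

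The hypersurface $S$ meets $\{t\le u_1\}$ over $z=0$ and $\{t\ge u_2\}$ over $z=(0.98,0,\dots,0)$. Thus
\[
P\cap\bigl(\{t\le u_1\}\cup\{t\ge u_2\}\cup S\bigr)
\]
is a connected subset of $D^*$. Let $D$ be the component of $D^*$ containing it.

We check that $D\supset G\cap\{|w|\ge e^5\}$. Each component of $G\cap\{|w|>e^5\}$ has a boundary point in $G$ with $|w|=e^5$. The component of $G\cap\{w=\mathrm{const}\}$ through any point with $|w|=e^5$ is pseudoconcave and lies in $D^*$. By Lemma \ref{over} it meets $P\cap\{t\ge u_2\}$, so it lies in $D$. This proves the inclusion. By Lemma \ref{none}, the set $G\setminus D$ contains no nonempty pseudoconcave subset of $G$.

As $G$ is simply connected, each component of $\partial D$ separates $G$. Hence the components $\Omega_l$ of $G\setminus\overline D$ are strictly pseudoconvex domains in $G$ with smooth connected boundaries.

Suppose that for every $l$ the CR function $f|_{\partial\Omega_l}$ is the boundary value of a function holomorphic in $\Omega_l$. By boundary uniqueness this function equals $f$ near $\partial\Omega_l$. We obtain $F\in\cO(P)$ with $F=f$ on $D\cap P$. For $i=1,2$, the identity theorem shows that $F$ equals the $i$-th branch of $f$ on the connected set $P\cap\inte K_i$. But the two branches differ at $(0,2)$.

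So Hartogs extension fails for some $\Omega_l$. Let $\Omega$ be its image under a biholomorphism $G\to\C^n$. Then $\overline\Omega$ contains no nonempty pseudoconcave set. By \cite{BDP} we have $\E(\Omega^+)\ne\C^n$. If this envelope were univalent, its complement would be a nonempty pseudoconcave subset of $\overline\Omega$. Theorem \ref{strict} is proved. \qed

\end{document}
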